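# Moment theorems for optimal location problems in dimensions 3, 8 and 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to place points of given density in $\mathbb R^d$ so as to minimize the mean of a nondecreasing function of the distance to the nearest point. In the plane this problem is solved by the moment theorem of L. Fejes Tóth. We prove two results in higher dimensions. First, the $E_8$ and Leech lattices are exact minimizers, among all configurations, for every cost that nearly saturates just beyond the packing radius. This includes truncated power costs and Gaussian costs of small variance. We also prove uniqueness, and we bound the number of defects by the excess energy. Second, in $\mathbb R^3$ we prove that the regular tetrahedron gives a lower bound for every nondecreasing cost. This interpolates between the packing bound of Rogers and the covering bound of Coxeter, Few and Rogers, and it gives a lower bound on the three-dimensional quantization constant for every Wasserstein exponent.

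## 1. Introduction

Let $g:[0,\infty)\to[0,\infty)$ be nondecreasing and right-continuous. We call such a function a *cost*. The optimal location problem for the uniform measure on the unit cube is
$$
\mathrm m(g,N):=\inf\Big\{\int_{[0,1]^d}g\big(N^{1/d}\operatorname{dist}(x,Z)\big)\,dx:\ Z\subset[0,1]^d,\ \#Z\le N\Big\}.
$$
For $g(s)=s^p$ this is the rescaled error of the best approximation of the Lebesgue measure by $N$ Dirac masses in the $p$-Wasserstein metric, and $\mathrm m(g,N)$ converges to Zador's constant $C_{p,d}$. Bounded costs arise in the same way from unbalanced optimal transport [9].

A set $Z\subset\mathbb R^d$ is *periodic* if it is a finite union of cosets of a lattice of full rank. If $\Pi$ is a period cell, we define
$$
\mathcal E_g(Z):=\frac1{|\Pi|}\int_\Pi g(\operatorname{dist}(x,Z))\,dx .
$$
Repeating a finite configuration periodically can only decrease distances. Hence
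$$
\mathrm m(g,N)\ge\inf\{\mathcal E_g(Z): Z\text{ periodic of density }1\}\qquad\text{for all }N. \tag{1.1}
$$

For $d=2$, Fejes Tóth [18] proved that the triangular lattice attains this infimum for every cost. His moment lemma for polygons also underlies the crystallization results of Bourne, Peletier and Theil [8] and of Bourne and Cristoferi [7]. The latter authors identify the lack of a substitute for that lemma as the obstacle to treating $d\ge3$. Gersho [19] conjectured that, for power costs, a tiling by congruent cells is asymptotically optimal in every dimension. For $d\geq 3$ we know of no nontrivial cost for which the minimum had been found, apart from costs that reduce the problem to sphere packing.

### 1.1. Main results

For $d\in\{8,24\}$ let $\Lambda$ be the $E_8$ lattice or the Leech lattice, of density $1$. Let $\ell$ be its minimal distance and $R$ its covering radius, so that $(\ell,R)=(\sqrt2,1)$ or $(2,\sqrt2)$. Put $L=\sqrt{17}$.

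We say that $z\in Z$ is *$\varepsilon$-close* if there are $Q\in O(d)$ and a bijection $v\mapsto w_v$ from $\Lambda\cap B_L(0)$ onto $Z\cap B_L(z)$ such that $w_0=z$ and $|w_v-z-Qv|\le\varepsilon$ for all $v$.

**Theorem 1.1** (Crystallization in dimensions 8 and 24). *Let $d\in\{8,24\}$. There exist $\ell/2<r_1<r_2<R$ and $\theta>0$ with the following property. Let $g$ be a cost such that*
$$
g(R)-g(r_2)\le\theta\,\big(g(R)-g(r_1)\big). \tag{1.2}
$$
*Then $\mathcal E_g(Z)\ge\mathcal E_g(\Lambda)$ for every periodic set $Z$ of density $1$.*

*If in addition $g(R)>g(\ell/2)$, then equality holds only when $Z$ is congruent to $\Lambda$. Moreover, for $\varepsilon\in(0,1)$, the proportion of points of $Z$ that are not $\varepsilon$-close is at most $C_g\,\varepsilon^{-2}\big(\mathcal E_g(Z)-\mathcal E_g(\Lambda)\big)$.*

**Corollary 1.2** (Asymptotic optimality). *Under (1.2), $\mathrm m(g,N)\ge\mathcal E_g(\Lambda)$ for all $N$, and $\lim_{N\to\infty}\mathrm m(g,N)=\mathcal E_g(\Lambda)$. This applies to:*

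1. *$g(s)=\min\{s,r\}^p$ and $g=\mathbf 1_{[r,\infty)}$, for all $p>0$ and $r\le r_2$;*
2. *$g(s)=1-e^{-\beta s^2}$, for all sufficiently large $\beta$;*
3. *$g(s)=s^p+A\,\mathbf 1_{[r_2,\infty)}(s)$, for all $p>0$ and all sufficiently large $A$.*

By case 1, these lattices maximize the fraction of space covered by equal balls that overlap slightly. Case 2 is the Gaussian–Hellinger quantization problem of [9] at low density. It also says that, for each sufficiently small noise variance, $\Lambda$ minimizes the maximum-likelihood error probability on the Gaussian channel among periodic constellations of the same density.

Our second result holds for all costs. Let $T\subset\mathbb R^3$ be a regular tetrahedron with vertex set $Z_T$. Let $\Omega=12\arccos\frac13-4\pi$ be the sum of its solid angles, and put $\varrho(T):=\Omega/(4\pi|T|)$. This is the density that the vertices would have if copies of $T$ tiled space.

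**Theorem 1.3** (Moment theorem in dimension three). *Let $Z\subset\mathbb R^3$ be periodic, of density at most $\varrho(T)$. Then, for every cost $g$,*
$$
\mathcal E_g(Z)\ge\frac1{|T|}\int_Tg(\operatorname{dist}(x,Z_T))\,dx .
$$

Let $C_{p,d}(\alpha)$ be the constant of Bouchitté, Jimenez and Mahadevan [5]. It is the limit as $\mathsf L\to\infty$ of $\mathsf L^{p/(d(1-\alpha))}$ times the least $W_p^p$ error on the unit cube, among discrete measures whose masses satisfy $\sum_im_i^\alpha\le \mathsf L$. In particular $C_{p,d}(0)=C_{p,d}$.

**Corollary 1.4** (Quantization constants). *For all $p\geq1$ and $\alpha\le0$,*
$$
C_{p,3}(\alpha)\ge\frac{\varrho(T)^{p/3}}{|T|}\int_T\operatorname{dist}(x,Z_T)^p\,dx .
$$

For $p=2$ the right-hand side is $0.2336\ldots$, the value conjectured as a lower bound in [13]. The ball gives $0.2309\ldots$ and the BCC lattice gives $0.2356\ldots$

**Remark 1.5** (What remains open). We do not prove Gersho's conjecture for power costs in any dimension. Theorem 1.1 excludes them, and its constants come from a compactness argument. Some restriction on $g$ is necessary when $d=8$, because $E_8$ is not a thinnest covering [14]. We do not expect Theorem 1.3 to be sharp in general, since regular tetrahedra do not tile space.

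### 1.2. Sketch of the proofs

The energy is not a sum of pair interactions, so the linear programming method does not apply to it directly. For Theorem 1.1 we use the sphere-packing function of [25, 11] as a Lagrange multiplier. Its slope at $\ell$ cancels the first variation of the energy of each nearly perfect Voronoi cell. The remainder in the Poisson formula pays for all other cells. Condition (1.2) ensures that this remainder, together with the convexity of the volume of a spherical cap, controls the many-body terms.

For Theorem 1.3 it is enough to bound the volume covered by balls of a fixed radius. Using the divergence theorem, we move this volume from the Voronoi cells to their facets, then to their edges, and then to their vertices. At each stage we replace the flux by a smaller one that is tangent to it at the regular tetrahedron. What remains at a vertex is nonnegative by an elementary inequality for the dual Delaunay tetrahedron.

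### 1.3. Literature on crystallization, packing and quantization

In dimension three, the BCC lattice is the optimal *lattice* quantizer for $p=2$ [2, 6] and for all $p\ge1$ [22]. Its stability under small periodic perturbations is established in [1, 23]. The four-dimensional lattice problem is treated in [21]. Coverage by overlapping balls is studied in [3, 17]. Theorem 1.3 contains the three-dimensional simplex bounds for packings [24] and coverings [15].

The $E_8$ and Leech lattices are the densest packings [25, 11], by the method of [10]. They are universally optimal for pair potentials [12], and a stability result for packings is in [4]. Our identification of limit configurations with even lattices adapts the uniqueness argument of [10]. The separation into regular points and defects follows Theil [26].

The tangent-plane strategy in Section 4 is modelled on Gruber's planar proof [20], as used in [7, 8]. Signed decompositions of Voronoi integrals over Delaunay simplices appear in [16].

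### 1.4. Organization of the paper

Section 2 collects the facts that we need. Section 3 proves Theorem 1.1 and Section 4 proves Theorem 1.3. The corollaries are deduced in Section 5.

## 2. Preliminaries

### 2.1. Notation

The Voronoi cell of $z\in Z$ is $V_z$, and $N$ is the number of points per period cell $\Pi$. Unless a range is shown, sums over points or Delaunay simplices run over one period. We identify radial functions with functions of the radius.

### 2.2. Facts about the $E_8$ and Leech lattices

We use the following from [14]. Up to isometry, $\Lambda$ is the only even unimodular lattice in $\mathbb R^d$ with no nonzero vector shorter than $\ell$. It is generated by its minimal vectors.

Let $V$ be the Voronoi cell of $0$ in $\Lambda$, and let $F_v=V\cap(V+v)$. This set is invariant under $x\mapsto v-x$. It is a facet exactly when $v$ is minimal, or when $d=24$ and $|v|^2=6$. The automorphism group is transitive on each of these two classes of vectors.

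**Theorem 2.1** ([25] for $d=8$, [11] for $d=24$). *There is a radial Schwartz function $f$ with $f(0)=\hat f(0)=1$ and $\hat f\ge0$ such that, for $r>\ell$,*
$$
f(r)=-\sin^2(\pi r^2/2)\,h(r),
$$
*where $h$ is continuous and positive.*

Poisson summation shows that $f$ and $\hat f$ vanish on $\Lambda\setminus\{0\}$. Differentiate the Poisson formula for $s\Lambda$ at $s=1$. All the zeros involved are critical points except $f(\ell)$, so $K\ell f'(\ell)=-d$, where $K$ is the number of minimal vectors. In particular $f'(\ell)<0$.

Write $f*Z=\sum_{z\in Z}f(\cdot-z)$.

**Lemma 2.2** (Linear programming bound with remainder). *For every periodic $Z$,*
$$
N-|\Pi|\le\sum_z\sum_{w\in Z\setminus\{z\}}f(w-z)-\frac1{\|\hat f\|_\infty}\int_\Pi|f*Z-1|^2\,dx .
$$

*Proof.* Let $S(k)=\sum_ze^{2\pi ik\cdot z}$, for $k$ in the dual of the period lattice. By Poisson summation and Parseval's identity,
$$
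\sum_z\sum_{w\ne z}f(w-z)=N-|\Pi|+\frac{(N-|\Pi|)^2}{|\Pi|}+\frac1{|\Pi|}\sum_{k\ne0}\hat f(k)|S(k)|^2,
$$
$$
\int_\Pi|f*Z-1|^2\,dx=\frac{(N-|\Pi|)^2}{|\Pi|}+\frac1{|\Pi|}\sum_{k\ne0}\hat f(k)^2|S(k)|^2 .
$$
Since $\hat f\geq0$ and $\|\hat f\|_\infty\ge1$, the claim follows. ∎

### 2.3. Facts about triangles and tetrahedra

For a triangle, let $b_1,b_2,b_3$ be the squared half-lengths of its edges, $\sigma=4\sum b_i$, and $s$ its squared circumradius. Let $\lambda_i$ be the barycentric coordinate of the circumcentre at the vertex opposite edge $i$. Put
$$
\nu:=s-\sigma/9\ge0,\qquad\Gamma:=\sum_i\lambda_i\big(b_i-\tfrac23\big)^2 .
$$

**Lemma 2.3.**

1. *We have $\sum\lambda_ib_i=\frac34s-\frac94\nu$. For acute triangles, $\nu\le s/9$.*
2. *If $s\le t\le1$, then $\Gamma\ge0$. If moreover the triangle is not acute, then $\zeta:=s-\sigma/8\ge0$ and*
$$
\Gamma\ge\big(\tfrac23-\tfrac t2\big)^2+\big(\tfrac83-\tfrac{11}4t\big)\zeta+\tfrac94\zeta^2 . \tag{2.1}
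$$
3. *Consider a tetrahedron with squared circumradius $t$, whose circumcentre has barycentric coordinates $\lambda_i$. If $\sigma_i$ belongs to the face opposite vertex $i$, then $\sum\lambda_i\sigma_i\le8t$.*

*Proof.* Let $e_j$ be the elementary symmetric functions of the $b_i$, and $\Delta$ the area. The classical formulas
$$
\Delta^2=4e_2-e_1^2,\qquad s\Delta^2=4e_3,\qquad \lambda_i=b_i(e_1-2b_i)/\Delta^2
$$
give
$$
\sum\lambda_ib_i=e_1-\tfrac32s,\qquad\sum\lambda_ib_i^2=\tfrac34e_1^2-\tfrac54e_1s-e_3/s .
$$
A triangle is acute exactly when $\sigma>8s$. This proves 1.

For acute triangles, $\lambda_i>0$ and so $\Gamma\ge0$. Otherwise $\max b_i\ge e_1/2$, and hence $e_3\le e_1^3/32$. Since $e_1=2(s-\zeta)$, we obtain $e_3/s\le(s^2-3s\zeta+3\zeta^2)/4$. Substitution gives (2.1) with $t=s$. The right-hand side of (2.1) decreases in $t\le1$, and at $t=1$ it equals $\frac1{36}-\frac\zeta{12}+\frac94\zeta^2>0$. This proves 2.

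For 3, put the circumcentre at the origin, and let $S$ be the sum of the six squared edge lengths. Then $S=16t-|\sum z_i|^2\le16t$. Since $\sum\lambda_iz_i=0$,
$$
\sum_i\lambda_i\sigma_i=S-\sum_{i,j}\lambda_i|z_i-z_j|^2=S-8t\le8t. \qquad∎
$$

## 3. Dimensions 8 and 24: Proof of Theorem 1.1

In this section $C$ denotes constants that depend only on $d$, and $C_\varepsilon$ may also depend on $\varepsilon$. We always assume that $\varepsilon$ is smaller than a dimensional constant.

### 3.1. Counting defects

Given $0<c<\varepsilon$, call $z\in Z$ *regular* if it is $\varepsilon$-close and $|w_v-z|<\ell+c$ for every minimal $v$. Let $N_{\rm irr}$ be the number of other points per period. Define
$$
\omega(z):=\sum_{\substack{w\in Z\\|w-z|\ge\ell+c}}|f(w-z)|,\qquad
\mathfrak s:=\sum_{z\in Z}\omega(z)\delta_z+\frac{|f*Z-1|^2}{\|\hat f\|_\infty}\,dx .
$$

**Lemma 3.1** (Defects are paid for by the remainder). *For each $\varepsilon$ there is $c\in(0,\varepsilon)$ such that every $(\ell-c)$-separated periodic set satisfies $N_{\rm irr}\le C_\varepsilon\,\mathfrak s(\Pi)$.*

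*Proof.* *Step 1.* We claim that, if $c$ is small enough, then $\mathfrak s(B_{1/c}(z))\le c$ implies that $z$ is $\varepsilon$-close. If not, take counterexamples $Z_j$ with $z=0$ and $c_j\to0$. A subsequence converges locally to an $\ell$-separated set $Z_\infty\ni0$. Since $f$ is a Schwartz function, $f*Z_\infty\equiv1$. By Theorem 2.1, all squared distances in $Z_\infty$ are even integers.

The identity $f*Z_\infty\equiv1$ shows that $Z_\infty$ spans $\mathbb R^d$. Averaging it over large balls shows that $Z_\infty$ has density $1$. All inner products in $Z_\infty$ are integers, so $Z_\infty$ generates an even lattice $\Lambda'$. An integral lattice has density at most $1$, so $\Lambda'$ is unimodular.

If $\Lambda'$ contained $u$ with $0<|u|<\ell$, then $Z_\infty$ would miss a point of each pair $\{x,x+u\}\subset\Lambda'$, and would have density at most $1/2$. Hence $\Lambda'$ is congruent to $\Lambda$.

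If $x\in\Lambda'\setminus Z_\infty$, then $f*Z_\infty(x)=0$, because $f$ vanishes on $\Lambda'\setminus\{0\}$. This is impossible, so $Z_\infty=\Lambda'$. No vector of $\Lambda$ has length $L$, so $0$ is $\varepsilon$-close in $Z_j$ for large $j$. This contradiction proves the claim.

*Step 2.* If $z$ is $\varepsilon$-close but not regular, then $\omega(z)\ge\min_{[\ell+c,\ell+\varepsilon]}|f|>0$. Thus $\mathfrak s(B_{1/c}(z))\ge1/C_\varepsilon$ at every irregular point. These balls have bounded overlap, and we sum over a period. ∎

### 3.2. The energy of a regular cell

For a regular point $z$, let $d_z\le\varepsilon$ be the least number such that $z$ is $d_z$-close.

**Lemma 3.2** (First variation). *Uniformly in $r\in(0,\infty]$,*
$$
|V_z\cap B_r(z)|=|V\cap B_r(0)|+\frac12\sum_{v}\mathcal H^{d-1}(F_v\cap B_r(0))\,\big(|w_v-z|-|v|\big)+O(d_z^2),
$$
*where the sum is over $v\in\Lambda$ with $0<|v|<L$.*

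*Proof.* We may assume that $z=0$ and $Q=I$. Since $L>2R$, the cell $V_z$ is cut out by the points $w_v$.

Consider the bisectors of the segments $[0,v]$, together with the sphere of radius $r$. The points of $B_{R+1}(0)$ that lie within $Cd_z$ of two of these surfaces form a set of volume $O(d_z^2)$. Outside this set, the two bodies differ only by thin layers over the sets $F_v\cap B_r(0)$. The signed thickness of the layer at $x$ is
$$
\frac{(v-x)\cdot(w_v-v)}{|v|}+O(d_z^2).
$$
The set $F_v\cap B_r(0)$ is symmetric about $v/2$. Hence the mean thickness is $\frac12(|w_v|-|v|)+O(d_z^2)$. ∎

Let $r_1=(\ell+\eta)/2$ and $r_2=\ell/2+\eta$, where $\eta\in(0,\varepsilon)$ will be chosen below. Let $m$ be the Stieltjes measure of $g$. For $s\le R$ we have
$$
g(s)=g(R)-\int_{(0,R]}\mathbf 1_{s<r}\,dm(r),
$$
and for $s>R$ the left-hand side is at least the right-hand side. Split the integral as $G_0+G_1+G_2$, according to whether $r$ lies in $(0,\ell/2]$, $(\ell/2,r_2]$ or $(r_2,R]$. Define
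$$
U(s):=\int_{\{x_1>s/2\}}G_1(|x|)\,dx,\qquad a:=-U'(\ell),\qquad\vartheta:=m((r_2,R]).
$$
If $\kappa_{d-1}$ is the volume of the unit ball of $\mathbb R^{d-1}$, then
$$
-U'(s)=\frac{\kappa_{d-1}}2\int_{(\ell/2,r_2]}\big(r^2-s^2/4\big)_+^{(d-1)/2}\,dm(r). \tag{3.1}
$$
Thus $a\ge C^{-1}\eta^{(d-1)/2}\,m((r_1,r_2])$. By (1.2), we can choose $\theta$, depending only on $d$ and $\eta$, so that
$$
\vartheta\le\eta a. \tag{3.2}
$$

**Lemma 3.3** (Convexity of the cap energy). *We have $U(\ell)\le2\eta a$, and*
$$
U(\ell-s)\ge\frac{as^2}{4\eta}\quad(0\le s\le\ell/2),\qquad
U(\ell+s)-U(\ell)+as\ge\frac{as^2}{4\varepsilon}\quad(|s|\le\varepsilon).
$$

*Proof.* By (3.1), $-U'$ is convex and nonincreasing on $[\ell/2,\infty)$, and both $U$ and $U'$ vanish from $\ell+2\eta$ onwards. Hence, for $s\geq0$,
$$
-U'(\ell+s)\le a\Big(1-\frac s{2\eta}\Big)_+,\qquad -U'(\ell-s)\ge a\Big(1+\frac s{2\eta}\Big),
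$$
the latter for $s\le\ell/2$. Integrate these inequalities and use $\eta<\varepsilon$. ∎

### 3.3. Proof of Theorem 1.1

*Step 1: The Lagrangian.* We have $\int_\Pi G_0(\operatorname{dist}(x,Z))\,dx\le N\int_{\mathbb R^d}G_0$, with equality for $\Lambda$. If $a=0$, then $G_1=G_2=0$ by (3.2), and the first assertion follows. So assume that $a>0$, which is the case when $g(R)>g(\ell/2)$.

Put $G=G_1+G_2$ and $\gamma=\int_VG$. Let $\mu=0$ if $d=8$. If $d=24$, let $\mu$ be the mean of $G_2$ over a facet $F_v$ with $|v|^2=6$. For minimal $v$ put
$$
a':=\frac12\int_{F_v}(G_2-\mu)\,d\mathcal H^{d-1},\qquad P:=\frac{a+a'}{|f'(\ell)|}.
$$
By (3.2), $0\le\mu\le\eta a$ and $|a'|\le C\eta a$. Hence $a/C\le P\le Ca$ when $\eta$ is small. By Lemma 3.3,
$$
\int_{\mathbb R^d}G-\gamma\le KU(\ell)+C\vartheta\le C\eta a. \tag{3.3}
$$
For periodic $Z$ of any density, define
$$
\mathcal J(Z):=\int_\Pi G(\operatorname{dist}(x,Z))\,dx-\gamma N+(P+\mu)(N-|\Pi|).
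$$
If $Z$ has density $1$, then $\mathcal E_g(Z)-\mathcal E_g(\Lambda)\ge-\mathcal J(Z)/|\Pi|$. We shall prove that $\mathcal J\le0$.

*Step 2: Removal of close points.* Suppose that $z$ has a neighbour at distance less than $\ell-C_1\sqrt\eta$. Delete $z$ and its periodic copies. By (3.3) and Lemma 3.3, the integral in $\mathcal J$ decreases by at most
$$
\int_{V_z}G(|x-z|)\,dx\le\gamma+C\eta a-C_1^2a/4 .
$$
If the dimensional constant $C_1$ is large enough, the deletion therefore increases $\mathcal J$ by at least $a$. We repeat this until the set is $(\ell-C_1\sqrt\eta)$-separated. If the set becomes empty, then $\mathcal J<0$.

Let $c$ be given by Lemma 3.1, and require that $C_1\sqrt\eta\le c$. In Steps 3 and 4, $Z$ denotes the separated set.

*Step 3: The energy of each point.* By Lemma 2.2,
$$
\mathcal J(Z)\le\sum_zj(z)-\frac P{\|\hat f\|_\infty}\int_\Pi|f*Z-1|^2\,dx,
$$
where
$$
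j(z):=\int_{V_z}\big(G(|x-z|)-\mu\big)\,dx-(\gamma-\mu)+P\sum_{w\ne z}f(w-z).
$$
The function $f(w-z)$ can be positive only when $\ell-C_1\sqrt\eta\le|w-z|<\ell$. This happens for at most $C$ points $w$. By (3.3), every point therefore satisfies
$$
j(z)\le C\sqrt\eta\,a-P\omega(z). \tag{3.4}
$$

Now let $z$ be regular, and put $s_v=|w_v-z|-\ell$ for minimal $v$. Distinct minimal vectors make an angle of at least $60^\circ$, and $r_2<\ell/\sqrt3-C\varepsilon$. Hence the bisectors belonging to minimal vectors cut disjoint caps from $B_{r_2}(z)$. The other bisectors miss this ball. Therefore
$$
\int_{V_z}G_1(|x-z|)\,dx-\int_VG_1=-\sum_{v\text{ minimal}}\big(U(\ell+s_v)-U(\ell)\big).
$$
Next we integrate Lemma 3.2 against $m$ over $(r_2,R]$, and subtract $\mu$ times its case $r=\infty$. By the choice of $\mu$, only the minimal vectors contribute at first order:
$$
\int_{V_z}\big(G_2(|x-z|)-\mu\big)\,dx-\int_V(G_2-\mu)=a'\sum_{v\text{ minimal}}s_v+O(\eta a\,d_z^2).
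$$
Finally, $Pf(\ell+s)\le-(a+a')s+Cas^2$ for $|s|\le\varepsilon$. When we add these three relations and apply Lemma 3.3, the linear terms cancel. We now fix $\varepsilon$ so small that the constant $1/(4\varepsilon)$ in that lemma exceeds $C+1$. With $\Sigma(z):=\sum_vs_v^2$, we obtain
$$
j(z)\le-a\Sigma(z)+C\eta a\,d_z^2-P\omega(z). \tag{3.5}
$$

*Step 4: Control of $d_z$.* Near a configuration that spans $\mathbb R^d$, the Gram matrix determines the configuration up to $O(d)$, with Lipschitz dependence. Thus
$$
d_z^2\le C\sum_{v,v'}\big(|w_v-w_{v'}|^2-|v-v'|^2\big)^2 .
$$
If $|v-v'|>\ell$, the corresponding term is at most $C\omega(w_v)$, because the zeros of $f$ beyond $\ell$ are exactly double. If $|v-v'|=\ell$, the term is at most $C\Sigma(w_v)$ when $w_v$ is regular, and at most $C$ otherwise. Each point occurs for at most $C$ centres $z$. By Lemma 3.1,
$$
\sum_{z\text{ regular}}d_z^2+N_{\rm irr}\le C_\varepsilon\Big(\sum_{z\text{ regular}}\Sigma(z)+\mathfrak s(\Pi)\Big). \tag{3.6}
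$$
On the other hand, (3.4) and (3.5) give
$$
\mathcal J(Z)\le-a\sum_{z\text{ regular}}\Sigma(z)-P\,\mathfrak s(\Pi)+C\sqrt\eta\,a\Big(\sum_{z\text{ regular}}d_z^2+N_{\rm irr}\Big).
$$
We fix $\eta$ small enough that (3.6) absorbs the last term. This determines $r_1$, $r_2$ and $\theta$, independently of $g$. We conclude that
$$
\mathcal J(Z)\le-\frac a{C_\varepsilon}\Big(\sum_{z\text{ regular}}d_z^2+N_{\rm irr}\Big)\le0. \tag{3.7}
$$

*Step 5: Stability and uniqueness.* Each deletion in Step 2 increases $\mathcal J$ by at least $a$, and each deleted point lies within distance $L$ of at most $C$ surviving points. Together with (3.7) and Chebyshev's inequality, this proves the stability estimate.

If equality holds, no point is deleted and every point is $0$-close. Since $L>2\ell$, the lattices attached to two points at distance $\ell$ have the same minimal vectors, and so they coincide. Thus $Z$ contains a congruent copy of $\Lambda$, and it equals that copy because both have density $1$. ∎

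## 4. Dimension three: Proof of Theorem 1.3

We scale so that $T$ has circumradius $1$. Its squared half-edge is then $2/3$, and its faces have squared circumradius $8/9$.

By the layer-cake formula, it suffices to prove the following for every $\tau>0$: balls of radius $\sqrt\tau$ about $Z$ cover no larger a fraction of space than balls of the same radius about $Z_T$ cover of $T$. This is immediate for $\tau\le2/3$ and for $\tau\ge1$. We fix $\tau\in(2/3,1)$.

### 4.1. Calibrations

For constants $p,q$, to be chosen below, put
$$
W(t):=p+q\,t^{-3/2}-\min\{1,(\tau/t)^{3/2}\}.
$$
A *calibration* is a pair of functions $\kappa_1(b,t)$, for $0<b\le t$, and $\kappa_2(\sigma,t)$, with $\kappa_2$ locally Lipschitz in $t$, that satisfies the following conditions.

- **(C1)** For each $b$, the function $t\mapsto\int_b^tW-(t-b)\kappa_1(b,t)$ is nondecreasing on $[b,\infty)$.
- **(C2)** For each triangle and almost every $t\ge s$,
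$$
\mathcal L:=\sum_i\lambda_i\kappa_1(b_i,t)-\kappa_2(\sigma,t)-2(t-s)\,\partial_t\kappa_2(\sigma,t)\ge0 .
$$
- **(C3)** For each tetrahedron with squared circumradius $t$, $\sum_i\lambda_i\kappa_2(\sigma_i,t)\ge0$.

**Lemma 4.1.** *If there is a calibration, then the covered fraction of space is at most $p+\frac{4\pi}3q\varrho$, where $\varrho$ is the density of $Z$.*

*Proof.* After enlarging the period and perturbing $Z$, we may assume that its Delaunay cells are tetrahedra. The field $\frac13W(|x-z|^2)(x-z)$ has divergence
$$
p-\mathbf 1_{|x-z|^2<\tau}+\tfrac{4\pi}3q\,\delta_z .
$$
Let $e^*$ be the Voronoi facet dual to a Delaunay edge $e$, and let $b$ be the squared half-length of $e$. With $t=\operatorname{dist}(x,Z)^2$, the divergence theorem gives
$$
\mathcal D:=p|\Pi|+\tfrac{4\pi}3qN-|\Pi\cap\{t<\tau\}|=\frac23\sum_e\sqrt b\int_{e^*}W(t)\,d\mathcal H^2 .
$$

In polar coordinates about the midpoint of $e$, the area element of $e^*$ is $\frac12\,dt\,d\phi$. Applying (C1) on each ray gives
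$$
\int_{e^*}W\,d\mathcal H^2\ge\frac12\oint_{\partial e^*}(t-b)\,\kappa_1(b,t)\,d\phi,
$$
whether or not the midpoint lies in $e^*$.

A side of $e^*$ is the Voronoi edge $F^*$ dual to a Delaunay triangle $F\supset e$. Parametrize it by the signed distance $y$ from the plane of $F$, so that $t=s+y^2$. On this side $(t-b)\,d\phi=h_e\,dy$, where $h_e$ is the signed distance from the circumcentre of $F$ to $e$. Moreover $\sqrt b\,h_e=\lambda_e|F|$. By (C2),
$$
\mathcal D\ge\frac13\sum_F|F|\int_{F^*}\sum_i\lambda_i\kappa_1(b_i,s+y^2)\,dy
\ge\frac13\sum_F|F|\int_{F^*}\frac d{dy}\big[y\,\kappa_2(\sigma,s+y^2)\big]\,dy .
$$

The endpoints of $F^*$ are the circumcentres of the two Delaunay tetrahedra $S$ that contain $F$. Each contributes $\frac13|F|\,y\,\kappa_2$, with $y$ measured towards the inside of $S$. The number $\frac13|F|y$ equals $|S|$ times the corresponding barycentric coordinate of the circumcentre of $S$. Hence
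$$
\mathcal D\ge\sum_S|S|\sum_i\lambda_i\kappa_2(\sigma_i,t_S)\ge0
$$
by (C3). ∎

### 4.2. The choice of the multipliers

Write $x=t-2/3$, and define for $t>0$
$$
\chi(t):=\int_0^1(1-\xi)\,W'(\tfrac23+\xi x)\,d\xi,\qquad\alpha(t):=W(\tfrac23)+x\chi(t).
$$
Thus $\alpha(t)$ is the mean of $W$ between $2/3$ and $t$. For $t\in[8/9,1]$ put $Y=t-8/9$ and $t_v=8/9+Yv^2$, and define
$$
\varphi(t):=\int_0^1\alpha(t_v)\,dv,\qquad\psi(t):=\int_0^1\big[\tfrac34\chi(t_v)+(1-v^2)\alpha'(t_v)\big]\,dv .
$$
Integration by parts gives
$$
\varphi+2Y\varphi'=\alpha,\qquad\psi+2Y\psi'=\tfrac34\chi+2\varphi'. \tag{4.1}
$$

We choose $p$ and $q$ so that
$$
\varphi(1)=0,\qquad\varphi'(1)+\tfrac89\psi(1)=0. \tag{4.2}
$$
To see that this is possible, note that $t\alpha'+\frac23\chi=x^{-1}\int_{2/3}^tuW'(u)\,du$. The second condition is therefore
$$
\int_0^1\frac1{t_v-2/3}\int_{2/3}^{t_v}uW'(u)\,du\,dv=0,\qquad t_v=\frac{8+v^2}9 . \tag{4.3}
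$$
Since $W'(t)=\frac32t^{-5/2}(\tau^{3/2}\mathbf 1_{t>\tau}-q)$, it determines a unique $q\in(0,\tau^{3/2})$. The first condition then determines $p$. Observe that $W$ is strictly convex and decreasing on $(0,\tau)$, and increasing on $(\tau,\infty)$.

Apply the computation of Lemma 4.1 inside $T$, with the exact flux $\kappa_1=\alpha$. If $F$ is a face of $T$, we obtain
$$
p|T|+\tfrac13q\Omega-|\text{covered part of }T|=\tfrac43|F|\int_0^{1/3}\alpha(\tfrac89+y^2)\,dy=\tfrac49|F|\varphi(1)=0 .
$$
So the covered fraction of $T$ is $p+\frac{4\pi}3q\varrho(T)$. Since $q>0$, Theorem 1.3 follows from Lemma 4.1 once we construct a calibration.

**Lemma 4.2** (Approximate convexity). *We have $\chi'>0$ on $(0,1]$, and $x^{5/2}\chi'$ is nondecreasing on $(2/3,1]$. In particular $\alpha''\ge-\chi'/2$ almost everywhere on $(2/3,1]$.*

*Proof.* For $t<\tau$, the convexity of $W$ gives $\chi'>0$. It remains to prove the monotonicity, since $\alpha''=2\chi'+x\chi''$. From $(x^2\chi)''=W'$ and $x\chi'=\int_0^1(2\xi-1)W'(\frac23+\xi x)\,d\xi$ we find
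$$
x^2\chi''+\tfrac52x\chi'=W'(t)-\int_0^1(\tfrac12+\xi)\,W'(\tfrac23+\xi x)\,d\xi. \tag{4.4}
$$
This is nonnegative for $t<\tau$, where $W'$ is increasing.

Let $t>\tau$. We claim that $\int_{2/3}^{\min\{t,8/9\}}W'\le0$. This is clear if $\tau\ge8/9$. If $\tau<8/9$ and the claim fails, then, for every $t'\ge8/9$,
$$
\int_{2/3}^{t'}uW'(u)\,du\ge\tau\int_{2/3}^{t'}W'(u)\,du>0,
$$
which contradicts (4.3).

Now let $u=\frac23+\xi x$. Since $x\le1/3$, we have $W'(u)\le W'(t)\big(3/(2+\xi)\big)^{5/2}$, and $u>8/9$ implies $\xi>2/3$. By the claim, the integral in (4.4) is at most $W'(t)$ times
$$
\int_0^1\big(\xi+\tfrac12\mathbf 1_{\xi>2/3}\big)\Big(\frac3{2+\xi}\Big)^{5/2}d\xi=(6\sqrt6-14)+\big((9/8)^{3/2}-1\big)<0.9 . \qquad∎
$$

For $t\in[8/9,1]$ put
$$
I_j:=\int_0^1v^{2j}\chi'(t_v)\,dv,\qquad J:=2YI_1 .
$$
Using $\alpha'=\chi+x\chi'$, the identity $\chi(t_v)=\chi(t)-2Y\int_v^1w\chi'(t_w)\,dw$, and (4.1), we obtain
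$$
\begin{aligned}
\varphi'&=\tfrac13\chi+\tfrac29I_1+\tfrac13YI_2,\\
\psi&=\tfrac{17}{12}\chi+\tfrac29(I_0-I_1)-Y\big(\tfrac52I_1+\tfrac13I_2\big),\\
2Y\psi'&=\tfrac29(3I_1-I_0)+Y\big(\tfrac52I_1+I_2\big).
\end{aligned} \tag{4.5}
$$

**Lemma 4.3** (Consequences of stationarity).

1. *On $[8/9,1]$, both $\psi$ and $\varphi'+\frac89\psi$ are nondecreasing, and $\chi\le J/10$.*
2. *We have $c:=-\psi(1)>0$, and $k:=\psi'(1)/c$ lies in $(3.6,13)$.*
3. *We have $\alpha(1)=\frac{16}{81}c$, $\chi(1)=\frac{8k-100}{27}c$ and $W(1)\ge(\frac{16}{81}+0.65)\,c$.*

*Proof.* The derivatives of $\psi$ and $\varphi'+\frac89\psi$ are
$$
\int_0^1v^2\big[\tfrac34\chi'+(1-v^2)\alpha''\big](t_v)\,dv,\qquad
\int_0^1v^2\big[\tfrac23\chi'+\tfrac{8+v^2}9\alpha''\big](t_v)\,dv .
$$
Both are nonnegative by Lemma 4.2.

Now take $t=1$. By (4.2) and (4.5),
$$
\chi(1)=\frac{54I_1-48I_0-I_2}{387},\qquad c=\frac{52I_1+7I_2-8I_0}{172},\qquad\psi'(1)=\tfrac{17}4I_1+\tfrac12I_2-I_0 .
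$$
In particular $\chi(1)\le6I_1/387\le J(1)/10$. For $t\in[8/9,1]$,
$$
J(1)=\int_{8/9}^13\sqrt{u-\tfrac89}\,\chi'(u)\,du\le J(t)+\chi(1)-\chi(t).
$$
Hence $\chi(t)\le J(t)/10$, which completes the proof of 1.

At $t=1$, the function $(2+v^2)^{5/2}\chi'(t_v)$ is nondecreasing in $v$. Its integral against the derivative of $(2+v^2)^{-3/2}v^j(1-v^2)$ is therefore nonpositive. For $j=1$ and $j=3$ this gives
$$
2I_0-8I_1\le0,\qquad6I_1-10I_2-2I_3\le0 .
$$
Thus $i_0:=4I_1-I_0\ge0$ and $i_2:=I_2-I_1/2\ge0$, and
$$
172\,c=\tfrac{47}2I_1+8i_0+7i_2,\qquad\psi'(1)=\tfrac12I_1+i_0+\tfrac12i_2 .
$$
It follows that $c>0$ and $k\ge172/47>3.6$.

The formulas for $\alpha(1)$ and $\chi(1)$ follow from (4.1) and (4.2). We also have
$$
172\,c\ge20I_1+7I_2\ge27I_2 .
$$
In particular $\chi(1)/c\le\frac6{387}\cdot\frac{172}{20}<\frac4{27}$, and so $k<13$.

Finally, Lemma 4.2 gives $\alpha'(1)-\alpha'(t_v)\ge-\frac12(\chi(1)-\chi(t_v))$. Multiply by $3v^2$ and integrate to get $\alpha'(1)\ge3\varphi'(1)-I_2/9$. Since $\varphi'(1)=8c/9$,
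$$
W(1)=\alpha(1)+\tfrac13\alpha'(1)\ge\Big(\frac{16}{81}+\frac89-\frac{172}{729}\Big)c>\Big(\frac{16}{81}+0.65\Big)c . \qquad∎
$$

### 4.3. The calibration for $t\le1$

A star denotes the value at $t=8/9$. By Lemma 4.3, $\chi_*\le0$. For $t<8/9$ put
$$
\varphi(t)=\alpha_*+\tfrac13\alpha'_*(t-\tfrac89),\qquad\psi(t)=\psi_*,\qquad E(t)=0 .
$$
For $t\in[8/9,1]$ put $E(t)=(\chi(t)-\chi_*)/t$. For all $t\le1$ define
$$
\kappa_1(b,t):=\alpha+\chi\,(b-\tfrac23)+E\,(b-\tfrac23)^2,\qquad\kappa_2(\sigma,t):=\varphi+\psi\,\frac{\sigma-8}9 .
$$

**Lemma 4.4.** *Conditions (C1)–(C3) hold for $t\le1$. On $(8/9,1]$, condition (C2) remains true if $E$ is replaced by the smaller number $\frac2{3t}M_+$, where $M:=\frac94\chi-\psi$.*

*Proof.* *Step 1: (C1).* A direct computation gives
$$
W-\partial_t\big[(t-b)\kappa_1\big]=(b-\tfrac23)^2\big[\chi'-E-(t-b)E'\big].
$$
For $t<8/9$ the bracket is $\chi'>0$. For $t>8/9$ it is affine in $b$, vanishes at $b=0$, and equals $\chi'-E$ at $b=t$. By Lemma 4.2,
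$$
E\le\frac Yt\Big(\frac32\Big)^{5/2}\chi'\le\chi' .
$$
So the bracket is nonnegative for $0<b\le t$.

*Step 2: (C3).* By Lemma 4.3, $\psi\le0$. By Lemma 2.3(3),
$$
\sum\lambda_i\kappa_2(\sigma_i,t)\ge\varphi+\tfrac89(t-1)\psi .
$$
The right-hand side vanishes at $t=1$. Its derivative is $\varphi'+\frac89\psi+\frac89(t-1)\psi'$, which is nonpositive by (4.2) and Lemma 4.3. Hence it is nonnegative for $t\le1$.

*Step 3: (C2) for $t<8/9$.* With $Y=t-8/9<0$, Lemma 2.3(1) gives
$$
\mathcal L=\big[\alpha(t)-\alpha_*-Y\alpha'_*\big]+\tfrac34(\tfrac89-s)\big(\chi_*-\chi(t)\big)+\nu\big(\psi_*-\tfrac94\chi(t)\big).
$$
The last term is nonnegative, because $\psi_*=\frac{17}{12}\chi_*+\frac4{27}\chi'_*$ and $\chi(t)\le\chi_*\le0$. The middle term is at least $\frac34|Y|(\chi_*-\chi(t))$.

If $t\ge2/3$, the first term is at least $-\frac12|Y|(\chi_*-\chi(t))$ by Lemma 4.2. If $t<2/3$, it equals $x(\chi(t)-\chi_*)-\frac29Y\chi'_*\ge0$. In both cases $\mathcal L\ge0$.

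*Step 4: (C2) for $t\in(8/9,1]$.* By (4.1) and Lemma 2.3(1),
$$
\mathcal L=2\psi'\,\mathcal Q-M\nu+E\,\Gamma,\qquad\mathcal Q:=(s-\tfrac89)^2+(t-s)\nu .
$$
Since $\psi'\ge0$ and $\Gamma\ge0$, there is nothing to prove if $M\le0$.

Suppose that $M>0$. Put $J_0=\frac23M$ and $D=\frac29(I_0-I_1)\ge0$. From (4.5), $\chi\le J/10$ and $I_2\le I_1$, we get $M\le\frac32J-D$. Thus
$$
J_0\le J-\tfrac23D\le\chi(t)-\chi_*=tE .
$$
From (4.5), $I_2\ge2I_1-I_0$ and $Y\le1/9$, we get
$$
2Y^2\psi'\ge\big(\tfrac29+\tfrac74Y\big)J-\tfrac32YD\ge\big(\tfrac29+\tfrac74Y\big)J_0 .
$$
It therefore suffices to prove that
$$
\big(\tfrac29+\tfrac74Y\big)\frac{\mathcal Q}{Y^2}-\frac32\nu+\frac\Gamma t\ge0. \tag{4.6}
$$

If $\nu\le2Y$, then minimizing over $s$ gives $\mathcal Q\ge Y\nu-\nu^2/4\ge Y\nu/2$. The first term in (4.6) is then at least $\frac{15}8\nu$, which is enough.

If $\nu\ge2Y$, then $\mathcal Q\ge Y^2+(t-s)^2\ge Y^2$. For an acute triangle, $\frac32\nu\le\frac16<\frac29$, and (4.6) holds. For any other triangle, $\nu\le(t+8\zeta)/9$. By (2.1), $t$ times the left-hand side of (4.6) is at least
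$$
\tfrac{11}6t^2-2t+\tfrac49-\big(\tfrac{49}{12}t-\tfrac83\big)\zeta+\tfrac94\zeta^2 .
$$
The discriminant of this quadratic in $\zeta$ is $\frac{25}{144}t^2-\frac{34}9t+\frac{28}9$. It is decreasing on $[8/9,1]$ and less than $-0.1$ at $t=8/9$. This proves (4.6). ∎

### 4.4. The calibration for $t>1$

We extend the calibration by homogeneity. Put $n=(100-8k)/27$ and $\epsilon=\frac49(k-11)_+$. By Lemma 4.3, $\chi(1)=-nc$ and $\frac23M(1)_+=\epsilon c$. For $t>1$ define
$$
\kappa_1(b,t):=c\,t^{1-k}H(b/t),\qquad\kappa_2(\sigma,t):=c\,t^{-k}\,\frac{8t-\sigma}9,
$$
where
$$
H(\xi):=\tfrac{16}{81}-n(\xi-\tfrac23)+\epsilon(\xi-\tfrac23)^2 .
$$

**Lemma 4.5.** *The extended functions form a calibration.*

*Proof.* Condition (C3) is Lemma 2.3(3).

By (4.2) and the definition of $k$, both $\kappa_2$ and $\partial_t\kappa_2$ are continuous at $t=1$. The new functions are homogeneous of degree $1-k$. After rescaling the triangle, (C2) at any $t>1$ therefore follows from the second assertion of Lemma 4.4 at $t=1$.

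It remains to check (C1). At $t=1$ the function $\kappa_1$ can only jump downwards, since $\epsilon c\le E(1)$. Such a jump is allowed. For $t>1$, write $\xi=b/t$, $\eta=1-\xi$ and $u=\xi-\frac23$. Then $\partial_t[(t-b)\kappa_1]=c\,t^{1-k}B$, where
$$
B=\tfrac{16}{81}\big(1-(k-1)\eta\big)+n\Big(-\frac13+\frac{k+5}3\eta-k\eta^2\Big)+\epsilon\Big(u^2\big(1-(k-1)\eta\big)-2\xi\eta u\Big).
$$
Since $W(t)\ge W(1)$, by Lemma 4.3 it is enough to prove that $B\le\frac{16}{81}+0.65$ for $\eta\in[0,1]$.

The third term vanishes for $k\le11$. For $11<k<13$, its bracket is at most $1/9$ if $\eta\le1/3$, and at most $\frac12|u|-\frac73u^2<\frac19$ otherwise. Since $\epsilon<8/9$, the third term is less than $0.1$.

If $k\le12.5$, then $n\ge0$, and maximizing over $\eta$ bounds the second term by
$$
\frac{116k-8k^2+2500/k-400}{972}.
$$
This function is decreasing in $k$. It is less than $0.63$ at $k=3.6$ and less than $0.14$ at $k=11$. The required bound follows.

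If $12.5<k<13$, then $-\frac4{27}<n<0$, and the sum of the first two terms is convex in $\eta$. At $\eta=0$ it is less than $\frac{16}{81}+0.05$. At $\eta=1$ it equals $(2-k)(\frac{16}{81}+\frac23n)<0$. The required bound follows again. ∎

Lemmas 4.1 and 4.5 complete the proof of Theorem 1.3.

## 5. Proofs of Corollaries 1.2 and 1.4

The lower bound in Corollary 1.2 follows from (1.1) and Theorem 1.1. For the upper bound, fix $\rho>1$. Take the points of $\rho N^{-1/d}\Lambda$ whose Voronoi cells meet the unit cube, and project them onto the cube. For large $N$ there are at most $N$ of them. Hence
$$
\limsup_{N\to\infty}\mathrm m(g,N)\le\int_Vg(\rho|x|)\,dx,
$$
and we let $\rho\downarrow1$. Condition (1.2) is immediate for the three families listed.

For Corollary 1.4, let $\alpha\le0$. By Jensen's inequality, a probability measure with $N$ atoms satisfies $\sum_im_i^\alpha\ge N^{1-\alpha}$. The constraint therefore forces $N\le\mathsf L^{1/(1-\alpha)}$. Now apply (1.1) and Theorem 1.3 with $g(s)=s^p$. ∎
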